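\documentclass[10pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\def\EE{{\mathbb E}}
\def\N{{\mathbb N}}
\def\ind{{\mathbf{1}}}
\def\eps{\varepsilon}
\newcommand\bp[1]{\noindent {\em Proof{#1}.} $\quad$}
\def\ep{\hfill $\Box$\medskip}

\title{The first $k$-regular subgraph of a random graph is born with the $k$-core}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In 2006, Pretti and Weigt predicted by the cavity method that, for $k\geq 4$, a sparse random graph acquires a $k$-regular subgraph at the same density as a $k$-core. Bollob\'as, Kim and Verstra\"ete conjectured that the two thresholds differ. We prove that the cavity prediction is correct for every sufficiently large $k$, in hitting-time form: with high probability, the edge that creates the $k$-core in the random graph process also creates a $k$-regular subgraph. At that moment, the number of $k$-regular subgraphs jumps from zero to $\exp\{(\frac14+o_k(1))\,n\sqrt k\,(\log k)^{3/2}\}$. We also determine, up to a factor polynomial in $k$, the proportion $k^{-(1+o_k(1))k}$ of the core that the largest of them misses.
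\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a finite graph and let $A\subseteq\N$ be a set of admissible degrees containing $0$. Writing $E_i$ for the set of edges at the vertex $i$, we give each $F\subseteq E$ the weight
\begin{equation}
\mu(F)=\prod_{i\in V}\ind\left(|F\cap E_i|\in A\right).
\end{equation}
The basic quantities attached to these local constraints are the number of solutions and the size of the largest one,
\begin{equation}
Z(G)=\sum_{F\subseteq E}\mu(F)\qquad\textrm{and}\qquad M(G)=\max\left\{|F|:\mu(F)=1\right\}.
\end{equation}
The \textit{cavity method} of statistical physics predicts their values on large locally tree-like graphs. Salez \cite{salez} justified it under a negative association assumption, which in the present setting says exactly that $A$ is an interval $\{0,1,\ldots,b\}$, and he pointed out that its true range of validity is unknown.

Constraints with a gap behave very differently. The basic example, to which we now restrict, is $A=\{0,k\}$ with $k\geq3$. Its non-empty solutions are the \textit{$k$-regular subgraphs} of $G$. They all lie in the \textit{$k$-core}, the largest subgraph of minimum degree at least $k$. Pittel, Spencer and Wormald \cite{psw} showed that the Erd\H{o}s-R\'enyi graph $G(n,c/n)$ acquires a $k$-core when $c$ crosses
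\begin{equation}
\label{eq:ck}
c_k=\min_{x>0}\ \frac{x}{\sum_{j\geq k-1}e^{-x}x^j/j!}.
\end{equation}
This leaves two questions:
\begin{enumerate}
\item \textbf{threshold}: how long after the $k$-core does the first $k$-regular subgraph appear?
\item \textbf{abundance}: how numerous and how large are the $k$-regular subgraphs when they appear?
\end{enumerate}

The first question has received two incompatible conjectural answers. Bollob\'as, Kim and Verstra\"ete \cite{bkv}, who bounded the threshold by $(4+o(1))k$, conjectured that it is strictly larger than $c_k$. Pretti and Weigt \cite{pw} studied the cavity equations numerically. They found a small gap for $k=3$, but predicted that the threshold equals $c_k$ for every $k\geq4$. For large $k$, the upper bound was lowered to $c_{k+2}$ by Pra\l at, Verstra\"ete and Wormald \cite{pvw}, to $c_{k+1}$ by Chan and Molloy \cite{cm}, and to $c_k+e^{-\Theta(k)}$ by Mitsche, Molloy and Pra\l at \cite{mmp}. Letzter \cite{letzter} proved that the threshold is sharp, and Gao \cite{gao} that the first $k$-regular subgraph covers most vertices when $k$ is large. As far as we know, the threshold had not been determined for any $k\geq3$.

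In this paper we answer both questions for all large $k$. Let $(G_m)_{m\geq0}$ be the random graph process on $n$ vertices, in which edges are added one by one in uniformly random order. Let $\tau_k$ be the first time at which the $k$-core is non-empty. Let $\lambda_k$ be the minimizer in (\ref{eq:ck}), and set
$$\theta_k=\frac{(\lambda_k/k)^k}{k!}=k^{-(1+o_k(1))k},$$
where $o_k(1)$ denotes a deterministic quantity tending to $0$ as $k\to\infty$.

\begin{theorem}[Regular subgraphs at the birth of the core]
\label{th:main}
There is $k_0$ such that, for every fixed $k\geq k_0$, the following holds with probability tending to $1$ as $n\to\infty$. The graph $G_{\tau_k}$ contains a $k$-regular subgraph. Moreover, if $H$ is its $k$-core, then
\begin{equation}
\label{eq:size}
k^{-3}\theta_k\ \leq\ \frac1n\left(|V(H)|-\frac2kM(G_{\tau_k})\right)\ \leq\ k^{31}\theta_k,
\end{equation}
\begin{equation}
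\label{eq:entropy}
\left|\frac{\log Z(G_{\tau_k})}{n\sqrt k\,(\log k)^{3/2}}-\frac14\right|\ \leq\ o_k(1).
\end{equation}
\end{theorem}

In particular, for $k\geq k_0$ the threshold for a $k$-regular subgraph in $G(n,c/n)$ is exactly $c_k$. This confirms the prediction of \cite{pw} for these $k$, and disproves the conjecture of \cite{bkv}. It also follows that, for any set $A$ whose least positive element is $k\geq k_0$, the first non-empty solution appears at time $\tau_k$ with high probability. The constant $k_0$ given by the proof is very large, and the cases $4\leq k<k_0$ remain open. We do not prove the exact cavity formula for $\frac1n\log Z$ at fixed $k$.

Let us explain the difficulty. As noted in \cite{pvw}, the core has no spanning $k$-regular subgraph, because a positive proportion of its vertices have more than $k$ neighbours of degree exactly $k$. Linearly many vertices must therefore be deleted. The approach of \cite{mmp} is to delete troublesome vertices and to control the ensuing cascade. This requires the connected clusters of degree-$k$ vertices to be subcritical. At the birth of the core, however, they are exactly critical, as is well known in physics \cite{gdm}, and their mean size diverges.

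Our construction produces no cascade, because it never deletes a vertex of degree larger than $k$. Such a vertex has to lose a prescribed number of edges, and we regard the deletion of an adjacent cluster as one way of losing an edge. Since the vertex keeps $k$ edges, it can afford never to ask for the deletion of its $k-30$ largest adjacent clusters. The remaining clusters are rare, and the tail exponent of their size is of order $k$ instead of $1/2$. This is enough to satisfy all atypical vertices greedily. The typical ones are then handled by Tutte's factor theorem, as in \cite{pvw,cm,mmp}.

Section \ref{sec:prelim} collects notation and standard tools. Section \ref{sec:finite} gives a deterministic condition under which a finite graph has many large $k$-regular subgraphs. Section \ref{sec:random} shows that the newborn core satisfies it, and proves Theorem \ref{th:main}. Section \ref{sec:below} shows that a core of any smaller density would contain no $k$-regular subgraph. The degrees in the core are estimated in the Appendix.

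\section{Preliminaries}
\label{sec:prelim}

For $k\geq3$ and $x>0$, set
$$p_j(x)=e^{-x}\frac{x^j}{j!},\qquad \psi(x)=\sum_{j\geq k-1}p_j(x),\qquad h(x)=\frac{x}{\psi(x)},\qquad\rho(x)=\frac{p_{k-1}(x)}{\psi(x)}.$$
We have $\sum_{j\geq k}jp_j(x)=x\psi(x)$ and $kp_k(x)=xp_{k-1}(x)$. Thus, when the degrees are Poisson$(x)$ conditioned to be at least $k$, the proportion of half-edges attached to vertices of degree $k$ is $\rho(x)$. As $1/\rho$ is a power series with positive coefficients, $\rho'<0$ and $\rho$ decreases from $1$ to $0$. Moreover $h'=(1-(k-1)\rho)/\psi$. Hence $h$ decreases on $(0,\lambda_k)$, increases on $(\lambda_k,\infty)$, and
\begin{equation}
\label{eq:critical}
\rho(\lambda_k)=\frac1{k-1},\qquad h''(\lambda_k)>0,\qquad c_k=h(\lambda_k)>\lambda_k.
\end{equation}
At $x=k+a\sqrt{k\log k}$ with $a>0$ fixed, Stirling's formula gives $\rho(x)=k^{-(1+a^2)/2+o_k(1)}$. Therefore
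\begin{equation}
\label{eq:sigma}
\sigma:=\lambda_k-k=(1+o_k(1))\sqrt{k\log k}\qquad\textrm{and}\qquad c_k=(1+o_k(1))k.
\end{equation}

\begin{definition}[Excess and clusters]
Let $H$ be a graph of minimum degree at least $k$. The \emph{excess} of a vertex $v$ is $f(v)=d(v)-k$. We write $W=\{v:f(v)=0\}$ and $U=\{v:f(v)\geq1\}$. The \emph{clusters} are the connected components of $H[W]$.
\end{definition}

A $k$-regular subgraph that contains a vertex of $W$ contains all the edges at that vertex. So if it meets a cluster, it contains every edge incident to that cluster.

We write $d_Y(v)$ for the number of edges from $v$ to a set $Y$, and $g(S)=\sum_{v\in S}g(v)$ for a function $g$ on vertices. A \textit{$g$-factor} is a spanning subgraph in which every $v$ has degree $g(v)$.

\begin{lemma}[Tutte's condition]
\label{lm:tutte}
Let $G=(V,E)$ be a finite graph and let $g\colon V\to\N$ have $g(V)$ even. If $G$ has no $g$-factor, then there are disjoint $S,T\subseteq V$ such that
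\begin{equation}
\label{eq:tutte}
g(S)+\sum_{v\in T}d_{V\setminus S}(v)\ <\ g(T)+|R|,
\end{equation}
where $R$ is the union of all components of $G-S-T$ except a largest one.
\end{lemma}
\bp{} By Tutte's theorem \cite{tutte}, there are disjoint $S,T$ for which $g(S)+\sum_{v\in T}d_{V\setminus S}(v)-g(T)-q$ is negative, where $q$ counts the components $C$ of $G-S-T$ with $g(C)+\sum_{v\in C}d_T(v)$ odd. This quantity has the parity of $g(V)$, so it is at most $-2$. Finally $q\leq|R|+1$.
\ep

We will use the following standard consequence of Azuma's inequality \cite{mcdiarmid,wormald}. Let $\Phi$ be a function of $O(n)$ independent variables, of a uniform permutation of $O(n)$ points, or of a uniform pairing of $O(n)$ points. Suppose that changing one variable, performing one transposition, or switching two pairs, respectively, changes $\Phi$ by at most $L$. Then
\begin{equation}
\label{eq:azuma}
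{\mathbb P}\left(|\Phi-\EE\Phi|\geq x\right)\leq2\exp\left\{-\Omega\left(\frac{x^2}{nL^2}\right)\right\}.
\end{equation}

In sections \ref{sec:finite} and \ref{sec:random} and in the Appendix, we fix $\eps\in(0,\frac1{10})$, take $k$ large in terms of $\eps$, and then take $n$ large in terms of $k$. The symbols $O,\Omega,o$ refer to $n\to\infty$, and their constants may depend on $k$. The constants $C_1,C_2,C_3$ are absolute. We set
$$\alpha=\eps^2/100\qquad\textrm{and}\qquad\eta=e^{-\sqrt k}.$$

\section{The construction on finite graphs}
\label{sec:finite}

Let $H$ be a simple graph of minimum degree at least $k$, with at most $n$ vertices. A vertex is \textit{thick} if $f(v)\geq(1-\eps)\sigma$, and \textit{thin} otherwise. In particular, the vertices of $W$ are thin.

\begin{definition}[Options and reduced graph]
Suppose that each $v\in U$ \emph{declines} at most $k-30$ of the edges joining it to $W$. The other edges at $v$, including all those leading to $U$, are the \emph{options} of $v$. A cluster is \emph{active} if some option leads to it. The \emph{reduced graph} $H^\circ$ is the multigraph obtained from $H$ by deleting the inactive clusters and contracting each active cluster to one vertex, discarding its internal edges.
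\end{definition}

Every $v\in U$ has at least $f(v)+30$ options, and they are all edges of $H^\circ$. A declined edge also belongs to $H^\circ$ if its cluster is active.

\begin{definition}[Tame graphs]
We call $H$ \emph{tame} if it has the following properties.
\begin{enumerate}
\item[(T1)] $\sum_vf(v)^2\leq(1+\eps)\sigma^2n$, at least $(1-\eps/4)n$ vertices are thick, and at least $n/(4k)$ clusters are single vertices.
\item[(T2)] The set $B_0$ of those $v\in U$ which have $f(v)>k/100$, or more than $k/100$ thin neighbours, has size at most $\eta n$.
\item[(T3)] If $\emptyset\neq X\subseteq Y$ and $|Y|\leq\min(\sqrt k|X|,\,0.8n)$, then $\sum_{v\in X}d_Y(v)<0.9k|X|$.
\item[(T4)] Any two disjoint sets of at least $\alpha n$ vertices are joined by at least $\alpha^2kn/2$ edges.
\item[(T5)] The declined edges can be chosen so that the active clusters contain at most $\eta n$ vertices in total, and every set of $s\leq k^{-500}n$ vertices of $H^\circ$ spans at most $1.1s+4$ edges.
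\end{enumerate}
\end{definition}

\begin{theorem}[Regular subgraphs of tame graphs]
\label{th:tame}
A tame graph $H$ has a $k$-regular subgraph which misses at most one vertex outside the active clusters. Moreover,
\begin{equation}
\label{eq:count}
1-4\eps\ \leq\ \frac{4\log Z(H)}{n\sigma\log k}\ \leq\ 1+2\eps.
\end{equation}
\end{theorem}

We use only two operations: removing an edge of $H[U]$, and deleting a cluster together with all its incident edges. The surviving vertices of $W$ keep degree $k$. The \textit{load} of $v\in U$ is the number of edges it has lost, and the aim is to give every $v\in U$ load exactly $f(v)$.

First we enlarge $B_0$. As long as some vertex of $U$ outside the current set has two neighbours in it, we add that vertex. After $t$ additions the set spans at least $2t$ edges, so (T5) gives $2t\leq1.1(|B_0|+t)+4$ while $|B_0|+t\leq k^{-500}n$. The process therefore stops at a set $B$ such that
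\begin{equation}
\label{eq:B}
B_0\subseteq B\subseteq U,\qquad|B|\leq4\eta n,\qquad d_B(v)\leq1\ \textrm{ for all }v\in U\setminus B.
\end{equation}

\begin{lemma}[The atypical vertices]
\label{lm:greedy}
The two operations can be performed so that every $v\in B$ has load $f(v)$, every $v\in U\setminus B$ has load at most $1$, and $\sum_{v\in U}(f(v)-\mathrm{load}(v))$ is even. No edge of $H[U\setminus B]$ is removed, and at most one vertex outside the active clusters is deleted.
\end{lemma}
\bp{} Let $X\subseteq B$ and $v\in X$. Call an edge $e$ of $H^\circ$ at $v$ \textit{$X$-blocked} if some non-backtracking walk in $H^\circ$ of length at most $4$ leaves $v$ through $e$ and ends in $X$, possibly at $v$. Here non-backtracking means that consecutive edges are distinct.

We claim that every non-empty $X\subseteq B$ contains a vertex with fewer than $30$ edges that are $X$-blocked. Otherwise, choose from each $v\in X$ thirty such walks with distinct first edges. Their union has $s\leq91|X|\leq k^{-500}n$ vertices. In this union the vertices of $X$ have degree at least $30$ and the others have degree at least $2$, so there are at least $s+14|X|$ edges. By (T5), $14|X|\leq0.1s+4\leq9.1|X|+4$, which is impossible.

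Applying the claim repeatedly, we list $B$ as $v_1,v_2,\ldots$ so that fewer than $30$ edges at $v_i$ are $X_i$-blocked, where $X_i=\{v_1,\ldots,v_i\}$. To \textit{use} an option means to remove it if it leads to $U$, and to delete the cluster it leads to otherwise. We treat $v_1,v_2,\ldots$ in turn, and maintain the following invariant after step $i$:
\begin{center}
every $v\in X_i$ has load $f(v)$, and every $v\in U\setminus X_i$ has load at most $1$.
\end{center}
Before step $i$, the load $l$ of $v_i$ satisfies $l\leq1\leq f(v_i)$. At least $f(v_i)$ options of $v_i$ are not $X_i$-blocked, and we use $f(v_i)-l$ of them.

Let $e$ be one of these. It leads either to a vertex of $U\setminus X_i$, or to a cluster whose only edge to $X_i$ is $e$. Hence $e$ was not removed at an earlier step, and using it removes no edge at $X_i$ other than $e$ itself. This gives the first half of the invariant. For the second half, note that each edge lost by a vertex $u\in U\setminus X_i$ is the last edge of a non-backtracking walk of length at most $2$ from $X_i$ to $u$ which starts with a used option. Suppose that $u$ has lost two edges. One of them was lost at step $i$, say by using $e$. Joining the two corresponding walks at $u$ shows that $e$ is $X_i$-blocked, a contradiction.

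It remains to adjust the parity. In the current graph each $v\in U$ has degree $k+f(v)-\mathrm{load}(v)$ and every other vertex has degree $k$. So the sum in the statement can be odd only if $k$ is odd. By (T1), $\sum_vd(v)^2\leq4k^2n$, so a set of $xn$ vertices has at most $2k\sqrt x\,n$ neighbours in $H$. The set formed by $B$ and the active clusters has at most $5\eta n$ vertices, so fewer than $n/(4k)$ vertices lie within distance $2$ of it. By (T1), some cluster $\{w\}$ lies farther away. Its $k$ neighbours belong to $U\setminus B$ and have load $0$. If the sum is odd, we delete $w$.
\ep

\begin{lemma}[The typical vertices]
\label{lm:factor}
Let $V'=U\setminus B$. Let $g\colon V'\to\N$ satisfy $g\leq f$ everywhere and $g\geq\eps\sigma/2$ at thick vertices. If $g(V')$ is even, then $H[V']$ has a $g$-factor.
\end{lemma}
\bp{} Suppose not. Take $S,T,R$ as in Lemma \ref{lm:tutte}, and put $X=T\cup R$ and $L=V'\setminus(S\cup X)$. By (\ref{eq:tutte}), $X$ is non-empty. Since $g\leq k/100$ on $V'$,
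\begin{equation}
\label{eq:violation}
g(S)+\sum_{v\in T}d_{V'\setminus S}(v)\ <\ g(T)+|R|\ \leq\ \frac{k|X|}{100}.
\end{equation}
Let $S_1$ be the set of thick vertices of $S$, and let $Y=X\cup S_1$. By (\ref{eq:violation}), $|S_1|\leq k|X|/(50\eps\sigma)$, so $|Y|\leq\sqrt k|X|$ by (\ref{eq:sigma}). By (\ref{eq:B}), each vertex of $X$ has at least $0.98k$ thick neighbours in $V'$, and these lie in $Y\cup L$. All edges from $X$ to $L$ start in $T$, so by (\ref{eq:violation}) there are at most $k|X|/100$ of them. Hence $\sum_{v\in X}d_Y(v)\geq0.97k|X|$, and (T3) forces $|Y|>0.8n$.

Next, $|R|<3\alpha n$. Otherwise, we could find two disjoint sets of at least $\alpha n$ vertices with no edge between them, against (T4). Indeed, if $|L|\geq\alpha n$ we take $L$ and $R$. If not, all components in $R$ have size less than $\alpha n$, and we divide them into two suitable groups. Also $|T|<3\alpha n$. Otherwise $T$ would span at least $\alpha^2kn/2$ edges by (T4), whereas $g(T)+|R|\leq(2\sigma+1)n$ by (T1). This contradicts (\ref{eq:violation}).

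Consequently $|S_1|\geq0.79n$, and $g(S)\geq0.39\eps\sigma n$. On the other hand, the Cauchy-Schwarz inequality gives $g(T)+|R|\leq\sqrt{6\alpha}\,\sigma n+n\leq0.3\eps\sigma n$. This again contradicts (\ref{eq:violation}).
\ep

\bp{ of Theorem \ref{th:tame}} Perform the operations of Lemma \ref{lm:greedy}. Then remove the edges of a factor given by Lemma \ref{lm:factor} for $g=f-\mathrm{load}$. What remains is the required $k$-regular subgraph.

To obtain many of them, we insert a step between the two lemmas. Let $D$ be the set of thick vertices outside $B$, so that $|D|\geq(1-\eps/2)n$. We remove $t=\lfloor(1-3\eps)\sigma n/2\rfloor$ edges of $H[D]$ one at a time, never taking more than $\Delta=\lceil(1-2\eps)\sigma\rceil$ at any vertex. At each stage, at most $2t/\Delta\leq(1-\eps)n$ vertices have reached this limit. At least $\eps n/2$ vertices of $D$ have not, so by (T4) there are at least $\alpha^2kn/2-t\geq\alpha^2kn/4$ choices for the next edge. The number of possible sets of $t$ edges is thus at least
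$$\frac{(\alpha^2kn/4)^t}{t!}\geq\left(\frac{\alpha^2k}{2\sigma}\right)^t.$$
After this step, $g=f-\mathrm{load}$ is non-negative, has even sum, and is at least $\eps\sigma-2$ on $D$. So Lemma \ref{lm:factor} still applies. The resulting $k$-regular subgraph misses at most $f(U)/2\leq\sigma n$ edges of $H[U]$, hence it arises from at most $2^{\sigma n}$ of our sets. As $\log(k/\sigma)=(\frac12+o_k(1))\log k$, the lower bound in (\ref{eq:count}) follows.

Conversely, a $k$-regular subgraph is determined by its vertex set and by the edges it misses inside that set. It misses at most $f(U)/2\leq(1+\eps)\sigma n/2$ such edges, and $H$ has at most $kn$ edges. Hence $Z(H)\leq2^n(2ek/\sigma)^{(1+\eps)\sigma n/2}$, which gives the upper bound.
\ep

\section{The core at its birth}
\label{sec:random}

\subsection{The configuration model}

By \cite{psw}, there is a sequence $\delta_n\to0$ such that, with high probability, $\tau_k$ lies in the window of those $m$ for which $c:=2m/n$ satisfies $|c-c_k|\leq\delta_n$. We treat each such $m$ separately and then take a union bound, a way of reaching the birth of the core also used in \cite{kls}. We say that an event holds \textit{with very high probability} (w.v.h.p.) if it fails with probability $O(n^{-2})$, uniformly in the window.

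Let $G^*$ be the multigraph obtained by attaching $2m$ half-edges to independent uniform vertices and pairing them uniformly at random. Equivalently, $G^*$ has $m$ independent edges with independent uniform endpoints. It is simple with probability bounded away from $0$, and conditionally on being simple it has the law of $G_m$. So any property which holds w.v.h.p. for $G^*$ also does for $G_m$.

\begin{lemma}[Expansion]
\label{lm:expansion}
W.v.h.p., $G^*$ satisfies (T3) and (T4), and hence so do its induced subgraphs.
\end{lemma}
\bp{} For fixed $X\subseteq Y$ as in (T3), put $s=|Y|$ and $y=s/n\leq0.8$. The variable $\sum_{v\in X}d_Y(v)$, in which loops count twice, is a sum of $m$ independent terms in $[0,2]$. Its mean is $cy|X|\leq1.01ky|X|$. By Chernoff's bound, it reaches $0.9k|X|$ with probability at most
$$\exp\left\{-0.45k|X|\left(\log z-1+1/z\right)\right\},\qquad z=0.89/y.$$
On $(0,0.8]$, the quantity $\log z-1+1/z$ is at least a positive absolute constant times $\log(e/y)$. Since $k|X|\geq\sqrt k\,s$, the probability is at most $(y/e)^{5s}$ for large $k$. There are at most $(2e/y)^s$ pairs $(X,Y)$ with $|Y|=s$, and summing over $s$ gives $O(n^{-3})$. In (T4), the number of edges between two fixed sets is binomial with mean at least $\alpha^2kn$. So (T4) fails with probability at most $4^ne^{-\alpha^2kn/8}$.
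\ep

The next lemma is a quantitative form of the analysis of Janson and Luczak \cite{jl}. It is proved in the Appendix.

\begin{lemma}[Degrees in the core]
\label{lm:degrees}
Let $H$ be the $k$-core of $G^*$. Given its half-edges and the vertices they are attached to, $H$ is obtained by a uniform pairing. W.v.h.p., either $H$ is empty, or its maximum degree is at most $\log n$ and there is a number $\lambda$ with
$$\lambda_k-O(n^{-1/6})\leq\lambda\leq\lambda_k+o(1)$$
such that $H$ has $np_j(\lambda)+O(n^{3/5})$ vertices of degree $j$, uniformly in $j\geq k$.
\end{lemma}

From now on, we condition on a non-empty degree sequence of this kind. For every fixed function $\varphi$ of polynomial growth,
\begin{equation}
\label{eq:moments}
\sum_{v\in H}\varphi(d(v))=n\sum_{j\geq k}\varphi(j)p_j(\lambda)+O(n^{2/3}).
\end{equation}
In particular, $H$ has $(1+o_k(1))kn$ half-edges. By (\ref{eq:critical}), the proportion $p$ of them attached to $W$ satisfies
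\begin{equation}
\label{eq:p}
\frac1{k-1}-o(1)\ \leq\ p\ \leq\ \frac1{k-1}+O(n^{-1/6}).
\end{equation}
Thus $k|W|=(1+o_k(1))n$.

\begin{lemma}[Local statistics]
\label{lm:local}
W.v.h.p., $H$ satisfies (T1) and (T2), and at least $\theta_kn/(4k)$ vertices send exactly $k+1$ edges to $W$.
\end{lemma}
\bp{} By (\ref{eq:moments}), $\sum f(v)^2\leq(\sigma^2+\lambda_k+o(1))n\leq(1+\eps)\sigma^2n$. Since $\sigma^2/k\to\infty$, Chebyshev's inequality shows that $(1-o_k(1))n$ vertices are thick, and that the thin vertices carry a proportion $q=o_k(1)$ of the half-edges. By the Poisson tail bound, at most $\eta n/2$ vertices have degree above $1.01k$.

Each remaining count changes by $O(1)$ under a switching, so by (\ref{eq:azuma}) it suffices to estimate its mean. A vertex of degree at most $1.01k$ has more than $k/100$ thin neighbours with probability at most $2^{1.01k}q^{k/100}+o(1)\leq e^{-k}$. The mean number of one-vertex clusters is $(1+o(1))|W|(1-p)^k\geq n/(3k)$. Finally, by Poisson thinning, the mean number of vertices sending exactly $k+1$ edges to $W$ is
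$$(1+o(1))\,n\,p_{k+1}\left(\frac{\lambda_k}{k-1}\right)\geq\frac{\theta_kn}{3k}.$$
\ep

\subsection{The active clusters}

A half-edge at $W$ is \textit{outer} if it is paired with a half-edge at $U$.

\begin{lemma}[Critical tail]
\label{lm:tail}
W.v.h.p., the number $N$ of outer half-edges is at least $0.9n$, and for every integer $1\leq s\leq n^{1/10}$, at most $C_2n/\sqrt s$ of them belong to clusters with at least $s$ vertices.
\end{lemma}
\bp{} The first claim follows from $\EE N=(1+o(1))k|W|(1-p)$ and (\ref{eq:azuma}). For the second, fix a half-edge at $W$ and reveal its partner. If it is outer, explore its cluster one pair at a time, until $s$ vertices are found or the cluster is exhausted. Each vertex found has at most $k-1$ further half-edges to examine. At most $ks$ pairs are revealed, and by (\ref{eq:p}) each leads to $W$ with conditional probability at most $\frac1{k-1}+O(n^{-1/6})$. So, outside an event of probability $O(sn^{-1/6})=o(s^{-1/2})$, the exploration is dominated by a Galton-Watson tree with offspring law $\mathrm{Bin}(k-1,\frac1{k-1})$. By the total progeny formula \cite{dwass}, this tree has exactly $t$ vertices with probability
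$$\frac1t\,{\mathbb P}\left(\mathrm{Bin}\left((k-1)t,\tfrac1{k-1}\right)=t-1\right)\leq C_1t^{-3/2},$$
because the binomial variable has variance at least $t/2$. Summing over $t\geq s$ and over the $k|W|\leq2n$ half-edges, the mean of our count is at most $C_2n/(2\sqrt s)$ for a suitable $C_2$. A switching changes the count by $O(s)$. So (\ref{eq:azuma}) with $x=n^{9/10}=o(n/\sqrt s)$ concludes the proof.
\ep

We now condition also on the pairs formed inside $W$, and assume the conclusion of Lemma \ref{lm:tail}. The outer half-edges are then sent to the half-edges at $U$ by a uniform injection. The other half-edges at $U$, which we call \textit{inner}, are paired uniformly among themselves.

List the outer half-edges cluster by cluster, in non-increasing order of cluster size. Put $J=\lfloor\frac1{3000}\log_2n\rfloor$, and give the $i$-th half-edge of the list the \textit{level} $\min(J,\lfloor\log_2(N/i)\rfloor)$. Then:
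\begin{enumerate}
\item[(a)] for $0\leq j\leq J$, at most $N2^{-j}$ outer half-edges have level at least $j$, and at least $n2^{-j-2}$ have level exactly $j$;
\item[(b)] a cluster with a half-edge of level $j<J$ has at most $C_34^j$ vertices, and all its outer half-edges have level at most $j+1$.
\end{enumerate}
Indeed, in (b), more than $N2^{-j-1}$ outer half-edges belong to clusters at least as large as the given one, so the size bound follows from Lemma \ref{lm:tail}. The outer half-edges of the cluster then form an interval of the list which is shorter than any level, whence the second assertion.

A half-edge at $U$ paired with an outer half-edge inherits its level. \textit{Each $v\in U$ declines its $k-30$ edges to $W$ of highest level}, or all of them if there are fewer. Ties are broken by a fixed ordering of the half-edges at $v$. We call a half-edge at $U$ \textit{optional} if it leads to $W$ and is not declined. Let $Y_j$ be the number of optional half-edges of level at least $j$.

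\begin{lemma}[Rarity of active clusters]
\label{lm:rare}
W.v.h.p., $Y_J=0$ and $Y_j\leq2k^{30}\theta_k2^{-1000j}n$ for all $j<J$. In that case the active clusters contain at most $3C_3k^{30}\theta_kn$ vertices.
\end{lemma}
\bp{} If $v\in U$ has $t_j(v)$ half-edges of level at least $j$, then
$$Y_j=\sum_{v\in U}\left(t_j(v)-(k-30)\right)^+\leq\sum_{v\in U}\binom{t_j(v)}{k-29}.$$
The ratio of $N$ to the number of half-edges at $U$ is at most $p/(1-p)\leq1/(k-3)$. By (a) and (\ref{eq:moments}),
\begin{eqnarray*}
\EE Y_j&\leq&\sum_{v\in U}\binom{d(v)}{k-29}\left(\frac{2^{-j}}{k-3}\right)^{k-29}\\
&\leq&\frac{(1+o(1))n}{(k-29)!}\left(\frac{2^{-j}\lambda_k}{k-3}\right)^{k-29}\ \leq\ k^{30}\theta_k2^{-(k-29)j}n.
\end{eqnarray*}
For $j=J$ this is $O(n^{-2})$, as $k$ is large. For $j<J$ we have $2^{-1000j}n\geq n^{2/3}$, and a transposition changes $Y_j$ by at most $2$. So (\ref{eq:azuma}) with $x=n^{3/5}$ gives the bound on $Y_j$. By (b), the active clusters contain at most $\sum_{j<J}C_34^jY_j$ vertices.
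\ep

\begin{lemma}[Sparsity of the reduced graph]
\label{lm:sparse}
W.v.h.p., every set of $s\leq k^{-500}n$ vertices of $H^\circ$ spans at most $1.1s+4$ edges.
\end{lemma}
\bp{} Condition further on which half-edges at $U$ are inner and on the levels of the others, and assume the conclusion of Lemma \ref{lm:rare}. This determines the optional half-edges. The remaining randomness consists of a uniform pairing of the inner half-edges and, for each $j$, a uniform bijection between the half-edges of level $j$ at $U$ and those at $W$. These are all independent.

Which clusters are active is still random, so we will name an active cluster by an optional half-edge leading to it. A \textit{link} in a set $S\subseteq U$ is one of the following.
\begin{itemize}
\item A pair of inner half-edges at $S$. Its \textit{weight} is $1/n$. It is \textit{realized} if the two half-edges are paired.
\item A triple $(a,i,b)$, where $a$ is an optional half-edge at $S$, of level $j$ say, $1\leq i\leq C_3k4^j$, and $b$ is a half-edge at $S$. Its weight is $2^{j+6}/n$. It is realized if $b$ is paired with the $i$-th outer half-edge of the cluster to which $a$ leads.
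\end{itemize}
A set of links is \textit{proper} if its pairs are disjoint, the last entries of its triples are distinct, and no half-edge is both the first entry of a triple and the last entry of a triple.

We claim that a proper set is realized with probability at most the product of its weights, provided that it has at most $n$ links. For the pairs this holds because there are more than $3n$ inner half-edges. For the triples, first reveal the partners of all first entries. Each triple $(a,i,b)$ then prescribes the partner of $b$. If $a$ has level $j$, then by (b) the prescription can be met only if $b$ has a level $j'\leq j+1$. At level $j'$, the number $r$ of unrevealed half-edges at $U$ is at least $n2^{-j'-2}-Y_{j'}\geq n2^{-j'-3}$. A uniform bijection between $r$-element sets takes $t$ prescribed values with probability at most $(r-t)!/r!\leq(e/r)^t$. Each triple therefore costs at most $e2^{j+4}/n$, and the claim follows.

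Next we bound the total weight of the links in $S$. Let $\ell(v)$ be the highest level of an optional half-edge at $v$, with $\ell(v)=0$ if there is none, and put $w(v)=d(v)8^{\ell(v)}$. Lemma \ref{lm:rare} gives $\sum_v2^{600\ell(v)}\leq2n$, and (\ref{eq:moments}) gives $\sum_vd(v)^{200}\leq(2k)^{200}n$. By the Cauchy-Schwarz inequality, $\sum_vw(v)^{100}\leq(3k)^{100}n$. If $|S|=s$, H\"older's inequality yields $w(S)\leq3ks^{0.99}n^{0.01}$. For $s\leq k^{-500}n$, the total weight is therefore at most
$$(1+64C_3k)\frac{w(S)^2}n\ \leq\ 9k^4s\left(\frac sn\right)^{0.98}\ \leq\ \frac se\left(\frac sn\right)^{0.97}.$$
Put $t=\lfloor1.1s\rfloor+5$. The probability that some $S$ of size $s$ carries a realized proper set of $t$ links is at most
\begin{equation}
\label{eq:union}
\binom ns\frac1{t!}\left(\frac se\right)^t\left(\frac sn\right)^{0.97t}\leq\left(e\left(\frac sn\right)^{0.06}\right)^s\left(\frac sn\right)^3\leq2^{-s}\left(\frac sn\right)^3.
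\end{equation}
The sum over $s$ is $O(n^{-3})$.

Finally, suppose that a set $X$ of at most $k^{-500}n$ vertices of $H^\circ$ spans more than $1.1|X|+4$ edges. For each active cluster $C\in X$, choose an optional half-edge $a_C$ leading to $C$. Let $S$ consist of $X\cap U$ and of the vertices carrying the $a_C$. If $y$ of the $a_C$ are carried by vertices of $X$, then $1\leq|S|\leq|X|-y$. Discard the corresponding $y$ edges of $H^\circ[X]$. Every other edge of $H^\circ[X]$ gives a realized link in $S$: a pair if it joins two vertices of $U$, and a triple $(a_C,i,b)$ if it joins a half-edge $b$ to a cluster $C$. These links form a proper set, and there are more than $1.1|X|+4-y\geq1.1|S|+4$ of them. This is the event excluded by (\ref{eq:union}).
\ep

\subsection{Proof of the main result}

Since $3C_3k^{30}\theta_k\leq\eta$, Lemmas \ref{lm:rare} and \ref{lm:sparse} give (T5). Combining Lemmas \ref{lm:expansion} to \ref{lm:sparse} and passing from $G^*$ to $G_m$, we obtain the following w.v.h.p. for each $m$ in the window. The core of $G_m$ is either empty, or it is tame, has at most $3C_3k^{30}\theta_kn$ vertices in active clusters, and has at least $\theta_kn/(4k)$ vertices with $k+1$ neighbours in $W$. The window contains $o(n)$ values of $m$. So with high probability the second alternative holds for the core $H$ of $G_{\tau_k}$.

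Theorem \ref{th:tame} now provides a $k$-regular subgraph missing at most $3C_3k^{30}\theta_kn+1\leq k^{31}\theta_kn$ vertices of $H$. Taking $\eps=1/20$ defines $k_0$, and proves both the first assertion of Theorem \ref{th:main} and the upper bound in (\ref{eq:size}). For the lower bound, consider a vertex with $k+1$ neighbours in $W$. Every $k$-regular subgraph misses one of these neighbours. As a vertex of $W$ has only $k$ neighbours, at least $\theta_kn/(4k^2)$ vertices of $H$ are missed. Finally $Z(G_{\tau_k})=Z(H)$, and (\ref{eq:entropy}) follows from (\ref{eq:count}) and (\ref{eq:sigma}), since $\eps$ can be taken arbitrarily small as $k$ grows.
\ep

\section{Below the critical density}
\label{sec:below}

The newborn core has Poisson$(\lambda_k)$ degrees conditioned to be at least $k$, and it has exponentially many $k$-regular subgraphs. One might expect them to survive a small decrease of the parameter. They do not: the core is born at the lowest density at which it could contain one.

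\begin{theorem}[No regular subgraph below $\lambda_k$]
\label{th:below}
Fix $k\geq3$ and $0<\lambda<\lambda_k$. Let $H_n$ be a uniform simple graph on $n$ vertices with prescribed degrees, all at least $k$. Assume that the empirical degree distribution has each of its moments bounded, and converges to the Poisson$(\lambda)$ law conditioned to be at least $k$. Then with high probability $H_n$ has no $k$-regular subgraph.
\end{theorem}
\bp{} We may work with the uniform pairing, which is simple with probability bounded away from $0$ \cite{janson}. Given its degrees, $H_n[W]$ is again a uniform pairing, and these degrees are asymptotically $\mathrm{Bin}(k,\rho(\lambda))$. Since $(k-1)\rho(\lambda)>1$, the Molloy-Reed criterion applies: with high probability the largest cluster $C$ contains $\Omega(n)$ vertices of degree $1$ in $H_n[W]$, see \cite{jlgiant}. So $C$ has $\Omega(n)$ outer half-edges. There are also $\Omega(n)$ vertices of degree $k+1$, so by (\ref{eq:azuma}) one of them sends all its edges to $C$ with high probability. In that case no $k$-regular subgraph meets $C$.

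Let $u$ be a uniform vertex. We find the core of $H_n-u$ by the procedure of the Appendix, treating $u$ as light from the start. Put $x=\lambda e^{-t}$. As in the Appendix, or by \cite{jl}, with high probability the number of living half-edges at light vertices is, until the procedure stops,
$$\frac{nx^2}{\sum_{j\geq k}p_j(\lambda)}\left(\frac1{h(\lambda)}-\frac1{h(x)}\right)+o(n).$$
The main term is positive for $0<x<\lambda$, because $h$ decreases on $(0,\lambda_k)$. So the core of $H_n-u$ has either $n-o(n)$ or $o(n)$ vertices. If $u\in C$, this core avoids $C$, and we are in the second case. Now apply the union bound (\ref{eq:union}) to pairs of half-edges only, with $t=\lfloor1.1s\rfloor+1$. It shows that for some $\delta>0$, with high probability every set of $s\leq\delta n$ vertices spans at most $1.1s$ edges. A core with $o(n)$ vertices is therefore empty.

When $u\in C$, every $k$-regular subgraph lies in the core of $H_n-u$. Hence the probability that $u\in C$ and that $H_n$ has a $k$-regular subgraph tends to $0$. Since $|C|=\Omega(n)$ with high probability and $u$ is independent of $H_n$, the theorem follows.
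\ep

\section*{Appendix: degrees in the core}

\bp{ of Lemma \ref{lm:degrees}} We use the continuous-time construction of \cite{jl}. Attach the $2m$ half-edges to their vertices, and give them independent exponential lifetimes of mean $1$. A vertex is \textit{light} if it has fewer than $k$ living half-edges. While some light vertex has a living half-edge, kill one such half-edge, wait for the next natural death, and pair the two. Each natural death is uniform among the living half-edges, so this reveals part of a uniform pairing. When the procedure stops, at time $T$ say, the living half-edges are those of the core, and their pairing is still uniform. This is the first assertion.

Let $X_v(t)$ be the number of half-edges at $v$ whose lifetime exceeds $t$. A vertex with $X_v(t)\geq k$ has not been light up to time $t$, so none of its half-edges has been killed. Hence the core consists of the vertices with $X_v(T)\geq k$, and these numbers are their degrees. Let $R(t)$ be the number of pairs not yet completed at time $t$. Then
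\begin{equation}
\label{eq:stop}
2R(t)\ \geq\ \sum_vX_v(t)\ind(X_v(t)\geq k)\quad\textrm{for }t\leq T,\qquad\textrm{with equality at }t=T.
\end{equation}

Continue the procedure after $T$ by killing arbitrary half-edges. Then $R$ is a death chain which leaves state $r$ at rate $2r-1$. So $R(t)$ lies stochastically between $\mathrm{Bin}(m,e^{-2t})$ and $1+\mathrm{Bin}(m-1,e^{-2t})$. Next, $X_v(t)$ has law $\mathrm{Bin}(2m,e^{-t}/n)$. The number of $v$ with $X_v(t)\geq j$ changes by at most $1$ when the vertex and lifetime of one half-edge are changed. This number and $R(t)$ are both monotone in $t$. We apply (\ref{eq:azuma}) at the times with $e^{-t}\in\{\frac1n,\frac2n,\ldots,1\}$, and note that w.v.h.p. all degrees are at most $\log n$. Writing $x=ce^{-t}$, we obtain w.v.h.p., uniformly in $t$ and $j$,
$$2R(t)=\frac{nx^2}c+O(n^{3/5})\qquad\textrm{and}\qquad\#\{v:X_v(t)=j\}=np_j(x)+O(n^{3/5}).$$
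The degree counts in the lemma thus hold with $\lambda=ce^{-T}$, and the right-hand side of (\ref{eq:stop}) equals $nx\psi(x)+O(n^{2/3})$.

Suppose that the core is non-empty. By Lemma \ref{lm:expansion} with $X=Y=V(H)$, it has more than $0.8n$ vertices, so $\lambda\geq1$. Then (\ref{eq:stop}) gives
$$h(x)\geq c-O(n^{-1/3})\ \textrm{ for }x\in[\lambda,c],\qquad h(\lambda)=c+O(n^{-1/3}).$$
As $c=c_k+o(1)$, the second relation yields $\lambda=\lambda_k+o(1)$. If $\lambda<\lambda_k$, the first relation applies to $x=\lambda_k<c$, and shows that $h(\lambda)\leq h(\lambda_k)+O(n^{-1/3})$. Since $h''(\lambda_k)>0$, we conclude that $\lambda\geq\lambda_k-O(n^{-1/6})$.
\ep

\end{document}
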